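\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\title{Closed Aspherical Manifolds Whose Center Is Not Realized by Loops of Homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb C P}
\newcommand{\RP}{\mathbb R P}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\hAut}{\operatorname{hAut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Map}{\operatorname{Map}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\begin{document}
\maketitle

\begin{abstract}
In dimension $5$ and in every dimension $\ge 7$, we construct a closed aspherical manifold whose fundamental group has infinite cyclic center, with a generator that is not traced out by any loop of homeomorphisms. Moreover, no nontrivial central element comes from a homotopy coherent circle action. Thus the conjecture of Conner and Raymond, disproved for actual circle actions by Cappell, Weinberger and Yan, fails even up to homotopy. The same construction shows that Nielsen realization fails up to isotopy.
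\end{abstract}

\section{Introduction}

The space $\hAut(M)$ of self homotopy equivalences of a closed aspherical manifold $M$ is completely understood. Its components form the group $\Out(\pi_1M)$. By Gottlieb \cite{gott}, the identity component is aspherical, and its fundamental group is the center of $\pi_1M$. A loop of self equivalences corresponds here to its \emph{trace}, the loop traveled by the base point.

The classical rigidity conjectures predict that all of this symmetry is geometric. For the components, the prediction is part of the Borel conjecture. For the center, it is the conjecture of Conner and Raymond \cite{cr} that a nontrivial center comes from a circle action. This would be a converse to the fact \cite{borel,cr} that the orbits of a nontrivial circle action on $M$ are nontrivial central elements.

Cappell, Weinberger and Yan \cite{cwy} found counterexamples in dimension $6$ and in dimensions $\ge 8$, building on the counterexamples of Block and Weinberger \cite{bw} to Nielsen realization. Their obstruction comes from surgery on an orbit space, so it needs an actual action. It does not address the following two weaker forms of the conjecture, which concern only the homotopy theory of the topological group $\Homeo(M)$.
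\begin{itemize}
\item Is every central element the trace of a loop of homeomorphisms? For a finitely generated center, this asks whether $\Homeo_0(M)\to\hAut_0(M)$ has a homotopy section, so that the torus predicted by Conner and Raymond exists at least as a homotopy factor.
\item If the center is nontrivial, does some nontrivial central element come from a homotopy coherent circle action, that is, from a map $BS^1\to B\Homeo(M)$?
\end{itemize}

There are reasons to expect positive answers. Suppose the dimension is large and $\pi_1M$ satisfies the Farrell--Jones conjectures. Then block homeomorphisms have the same homotopy type as self equivalences, so both answers are yes for block homeomorphisms. This is the starting point of the work on tautological classes in \cite{hllr}; see also \cite{bus}. Furthermore, the trace map from $\pi_1\Homeo(M)$ to the center is then a rational isomorphism \cite{farrell,elpuw}. We show that both answers are nevertheless no.

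\begin{theorem}\label{main}
Let $n=5$ or $n\ge 7$. There is a closed aspherical $n$-manifold $M$ whose fundamental group has infinite cyclic center $\langle z\rangle$, such that the following hold for every closed manifold $M'$ homotopy equivalent to $M$.
\begin{enumerate}
\item No loop of homeomorphisms of $M'$ has an odd power of $z$ as its trace.
\item For $l\ne0$, there is no fiber bundle over $\CP^{2|l|}$ with fiber $M'$ whose boundary map takes a generator of $\pi_2\CP^{2|l|}$ to $z^l$. Hence every map $BS^1\to B\Homeo(M')$ becomes null homotopic in $B\hAut(M')$.
\end{enumerate}
\end{theorem}

Manifolds and bundles are topological unless we say otherwise. The second statement implies that $M'$ has no nontrivial circle action. As in \cite{cwy}, the manifold $M$ is a mapping torus, and its fiber is a counterexample to a Nielsen problem.

\begin{theorem}\label{nielsen}
Let $q=4$ or $q\ge6$. There is a closed aspherical $q$-manifold $V$ with centerless fundamental group, and a homeomorphism $h$ of $V$ of order two in $\Out(\pi_1V)$, such that no homeomorphism homotopic to $h$ has square isotopic to the identity.
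\end{theorem}

So a finite group of outer automorphisms need not even lift to the mapping class group. For positive results on Nielsen realization, see \cite{dl,kremer}. Our method does not reach $n=6$, and it says nothing about the Conner--Raymond conjecture in dimension $4$.

The examples rest on one phenomenon. The homotopy class of $h$ is realized by an involution on a finite complex homotopy equivalent to $V$. In a cyclic cover, two lifts $s,t$ of the involution have \emph{disjoint} fixed sets, of complementary dimensions, and yet these carry homology classes with intersection number $\pm2$. This cannot happen for involutions of a manifold. A loop of homeomorphisms provides no fixed sets, but it does provide disjoint graphs for $s$ and $t$ in a family of manifolds. Interchanging the two coordinates preserves both graphs, and their intersection number in equivariant stable homotopy remembers the intersection number of the fixed sets modulo $4$.

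Several ideas are borrowed. The passage from an involution up to homotopy to its mapping torus is that of \cite{cwy}, and we close up our manifolds by the reflection trick of Davis \cite{davis}. Intersection invariants in equivariant stable homotopy go back to \cite{hq,crabb}; see also \cite{kw}. The final divisibility by $4$ is a case of the results of Bredon and Landweber \cite{bredon,land}, which we reprove. General obstructions to replacing fibrations by manifold bundles are developed in \cite{dww,ww}, and the obstruction here can be viewed as an elementary relative of those. Our fixed sets violate the gap condition under which Kirstein and Kremer \cite{kk} make equivariant Poincar\'e spaces isovariant.

\section{Construction}

Throughout, $q=4$ or $q\ge 6$, and
\[
n=q+1,\qquad p_0=\lceil q/2\rceil,\qquad p_1=\lfloor q/2\rfloor .
\]
The first two steps build the manifolds. The next three define and compute the obstruction, and the last one proves the theorems.

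\bigskip

\noindent{\bf Step 1}. Dihedral actions with linked fixed spheres.

\bigskip

Let $D$ be the infinite dihedral group, acting on $\R$ with generators $s(r)=-r$ and $t(r)=1-r$. Then $g=ts$ is translation by $1$, and $g^is$ is the reflection at $i/2$. For any action of $D$, we write $\Sigma_i$ for the fixed set of $g^is$.

\begin{proposition}\label{link}
There is a proper cocompact PL action of $D$ on a $(q-1)$-manifold $\bar Y$ with the following properties.
\begin{enumerate}
\item $\bar Y$ has the integral homology of $S^{q-2}$, and is simply connected if $q>4$.
\item $\Sigma_i$ is a sphere, of dimension $p_0-1$ for even $i$ and $p_1-1$ for odd $i$.
\item For odd $i$, the linking number $\lk(\Sigma_0,\Sigma_i)$ is $\pm2$ if $i=\pm1$, and $0$ otherwise.
\end{enumerate}
\end{proposition}

\begin{proof}
First let $q=2j$. Start with $\R\times S^{2j-2}$, where each reflection in $D$ acts on $S^{2j-2}\subset\R^j\times\R^{j-1}$ by $(u,v)\mapsto(u,-v)$. The fixed sets are the spheres $\Sigma_i=\{i/2\}\times S^{j-1}$. We will link them by surgery in their complement.

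Near a fixed point, a reflection has the form $s(x,y,r)=(x,-y,-r)$ on $\R^{j-1}\times\R^{j-1}\times\R$. Consider the $j$-disk
\[
\Delta=\{(y,y,r): |y|^2+(r-1)^2\le4\}
\]
and its boundary $\mu$. The disk meets the fixed set once, transversely. The spheres $\mu$ and $s\mu$ are disjoint, and $\mu$ meets $s\Delta$ only at $(0,0,-1)$, transversely. So $\mu$ has linking number $\pm1$ with the fixed set and with $s\mu$. The two signs can be chosen independently, by reflecting an $x$-coordinate and by reorienting $\mu$.

Place a small copy $\mu$ of this sphere near a point of $\Sigma_0$. Inside a small $t$-invariant ball $O$ centered on $\Sigma_1$, place two more copies $\mu_\pm$, in disjoint invariant balls, with
\[
\lk(\mu_\pm,\Sigma_1)=1,\qquad \lk(\mu_\pm,t\mu_\pm)=\pm1 .
\]
Let $\kappa\subset O$ be an oriented band sum of $\mu_+$ and $\mu_-$, and let $A$ be a band sum of $\mu$ and $\kappa$. We take the bands thin, along arcs in general position that avoid the interiors of the three spanning disks. Then the translates of the bands are disjoint and meet the spheres only where they are attached. The spheres $dA$, $d\in D$, are therefore disjoint from each other and from the fixed sets, and linking numbers add under the band sums. In particular $\lk(\kappa,t\kappa)=0$, and the only nonzero linking numbers of $A$ with its translates and with the fixed sets are
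\[
\lk(A,sA)=\pm1,\qquad \lk(A,\Sigma_0)=\pm1,\qquad \lk(A,\Sigma_1)=2 .
\]
The sphere $A$ bounds an embedded disk, which gives it a framing with self-linking zero. Let $\bar Y$ be the result of equivariant surgery on all the $dA$.

The complement of the $dA$ is $(j-2)$-connected. Its $(j-1)$-st homology is free on the meridians $x_d$, and the class of a cycle is given by its linking numbers. Surgery on $dA$ kills $x_{ds}$. So the reduced homology of $\bar Y$ vanishes below degree $j$, and $\bar Y$ is simply connected if $j>2$. Poincar\'e duality for $\bar Y/\langle g\rangle$ with coefficients in $\Z[g,g^{-1}]$ now gives (1). The fixed sets have not changed, which gives (2).

If we remove $\Sigma_0$ as well, there is one more meridian $x$, and the surgery relations become $x_{ds}=\pm\lk(dA,\Sigma_0)\,x$. Thus $x_d=\pm x$ for $d=1,s$, and $x_d=0$ for all other $d$. For odd $i$ we have $\Sigma_i=d\Sigma_1$ for some $d$, and this sphere represents $\pm2x_d\pm2x_{dt}$. This gives (3).

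Now let $q=2j+1$, so that $j\ge3$. Let $D'=\langle s,tst\rangle$, the subgroup of index two containing the reflections $g^is$ with $i$ even. We claim that the $(2j-1)$-manifold $\bar Y$ just constructed bounds a contractible PL manifold $W$ with a proper cocompact $D'$-action, in which each reflection fixes a $j$-disk.

For $j\ge3$, links of two $(j-1)$-spheres in a $(2j-1)$-ball are classified by the linking number \cite{haef}. So $\kappa$ and $t\kappa$ bound disjoint disks in $O$. By general position, the band from $\mu$ to $\kappa$ can be chosen to miss the interiors of all translates of these disks. The group $D'$ permutes the translates of $O$ freely. Sliding across the disks therefore gives a $D'$-equivariant isotopy from the link $\{dA\}$ to the link $\{d\mu\}$.

Surgery on $\mu\cup s\mu$ replaces an invariant ball by a contractible manifold with the same boundary. By the PL Poincar\'e theorem, the old ball and its replacement together form a sphere. It carries an involution with fixed set $S^{j-1}$. Attach the cone on this sphere to $\R\times D^{2j-1}$ along the old ball, and do the same at all translates. The result is $W$.

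Finally, let $D$ act on $[-1,1]$ through $D/D'=\{\pm1\}$, and form
\[
\bar Y\times[-1,1]\ \cup\ D\times_{D'}W .
\]
This $2j$-manifold has the homotopy type of the suspension of $\bar Y$. For even $i$, the new fixed set is $\Sigma_i\times[-1,1]$ capped off by two disks. For odd $i$ it is $\Sigma_i\times0$, which bounds a chain in $\bar Y\times 0$, so the linking numbers are unchanged. This is the required manifold for $q=2j+1$.
\end{proof}

\bigskip

\noindent{\bf Step 2}. The aspherical manifolds.

\bigskip

Let $Y=\bar Y/\langle g\rangle$. It is a closed PL manifold with an involution $\iota$. It bounds a compact manifold $C\simeq S^1$ whose universal cover has boundary $\bar Y$. For $q=4$, this is the theorem that a closed orientable $3$-manifold whose fundamental group maps onto $\Z$ with perfect kernel bounds a homotopy circle inducing that map \cite[11.6A]{fq}. For $q\ge6$, the manifold $Y$ is homotopy equivalent to a sphere bundle over the circle. By topological surgery it is homeomorphic to that bundle \cite{wall,ks}, and $C$ is the disk bundle.

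In both cases $C$ is rigid: a self homotopy equivalence that is a homeomorphism on $Y$ is homotopic rel $Y$ to a homeomorphism. See \cite[11.5]{fq} for $q=4$ and \cite{wall,ks} for $q\ge6$.

Choose a $D$-equivariant PL map $\bar Y\to\R$. Let $K$ be the mapping cylinder of the induced map $Y\to\R/\Z$, with projection $\theta_0\colon K\to\R/\Z$. The involution $\iota$ extends to $K$, with $\theta_0\iota=-\theta_0$, and its fixed set consists of the cones on $\Sigma_0$ and $\Sigma_1$. There is a homotopy equivalence $K\to C$ rel $Y$. By rigidity, $\iota$ corresponds up to homotopy rel $Y$ to a homeomorphism $h$ of $C$.

Now apply the reflection trick. Let $L$ be the barycentric subdivision of an invariant triangulation of $Y$. For $0\le i<q$, consider the vertices of $L$ that are barycenters of $i$-simplices, and let $Y_i$ be the union of their dual cells with respect to $L$. Each $Y_i$ is an invariant disjoint union of balls. Define
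\[
V=C\times\{0,1\}^q/\!\sim,\qquad X=K\times\{0,1\}^q/\!\sim,
\]
where $(x,w)\sim(x,w')$ if $x\in Y_i$ for every $i$ with $w_i\ne w_i'$. We call the copies of $C$ or $K$ \emph{chambers}, and the one with $w=0$ the \emph{base chamber}. Working chamber by chamber, we get a homeomorphism $h$ of $V$, an involution $\iota$ of the finite complex $X$, and a homotopy equivalence $X\to V$ under which they correspond.

By \cite[Section 11.1]{davis}, $V$ is a closed aspherical manifold. Its fundamental group contains $g$ and has finite index in $\mathcal W\rtimes\langle g\rangle$, where $\mathcal W$ is the right angled Coxeter group of the lift of $L$ to $\bar Y$. A nontrivial power of $g$ preserves no finite nonempty set of Coxeter generators. So it fixes no nontrivial element of $\mathcal W$, and its centralizer is $\langle g\rangle$. It follows that $\pi_1V$ is centerless. Since $\iota$ negates the nonzero class of $\theta_0$ in $H^1(X;\Z)$, the homeomorphism $h$ has order exactly two in $\Out(\pi_1V)$.

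Let $M$ be the mapping torus of $h$. It is a closed aspherical $n$-manifold, and
\[
M\simeq X\times_{\Z_2}S^1 .
\]
Basing at a fixed point of $\iota$, its fundamental group is $\pi_1X\rtimes_{\iota_*}\Z$. Since $\iota_*$ is not inner and $\pi_1X$ is centerless, the center is generated by the square $z$ of the stable letter. The circle acts on the complex $X\times_{\Z_2}S^1$ through the second factor, with orbit $z$.

\bigskip

\noindent{\bf Step 3}. A cyclic cover that isolates the base chamber.

\bigskip

Every chamber contains the linking of Step 1. To keep these contributions from canceling, we pass to a cover in which only one of them remains.

On each ball of $Y_i$, the map $2\theta_0$ lifts to $\R$. If $\iota$ preserves the ball, it fixes its center, and we take the lift vanishing there. If $\iota$ interchanges two balls, we choose a lift on one and transport its negative to the other. Extending and averaging, we obtain $\phi_i\colon K\to\R$ with $\phi_i\iota=-\phi_i$ and $\phi_i\equiv2\theta_0$ on $Y_i$. Hence
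\[
\theta'(x,w)=\sum_iw_i\bigl(2\theta_0(x)-\phi_i(x)\bigr),\qquad \theta=\theta_0+2\theta'
\]
are well defined maps $X\to\R/\Z$ that are negated by $\iota$. Put $k=(4q+1)!$ and
\[
\hat X=\{(x,r)\in X\times\R/k\Z:\ r\equiv\theta(x)\bmod\Z\}.
\]
This is a connected cyclic cover of $X$. The group $D$ acts on it by
\[
s(x,r)=(\iota x,-r),\qquad t(x,r)=(\iota x,1-r),\qquad g(x,r)=(x,r+1).
\]
The fixed sets $\hat X^s$ and $\hat X^t$ are disjoint. Let $F$ be the part of $\hat X^t$ where $r=1/2$. On the rest of $\hat X^t$ we have $r=(k+1)/2$.

\begin{lemma}\label{isolate}
For a chamber other than the base chamber, no component of its preimage in $\hat X$ meets both $\hat X^s$ and $\hat X^t$.
\end{lemma}

\begin{proof}
On the chamber $w$ we have $\theta=a\theta_0-\phi$, where $a=1+4\sum w_i$ divides $k$, and $\phi$ is real valued and vanishes at the fixed points of $\iota$. On the preimage of the chamber, $r+\phi(x)-a\theta_0(x)$ is well defined modulo $a$ and takes integer values, so it is locally constant. Twice this function is $0$ on $\hat X^s$ and $1$ on $\hat X^t$. These values differ modulo $a$ when $w\ne0$.
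\end{proof}

We also need the double cover $X_2=\{(x,r)\in X\times\R/2\Z: r\equiv\theta_0(x)\}$, with $s$ and $t$ given by the same formulas. It is built from copies of the double cover $(K_2,Y_{(2)})$ of $(K,Y)$ just as $X$ is built from $(K,Y)$. The map $(x,r)\mapsto(x,r-2\theta'(x))$ is a covering $\hat X\to X_2$ that commutes with $s$ and $t$. In $K_2$, the involution $s$ fixes the cones on $\Sigma_0,\Sigma_2$, and $t$ fixes the cones on $\Sigma_1,\Sigma_3$. So $\hat X^s$ is a union of cones of dimension $p_0$, and $\hat X^t$ is a union of cones of dimension $p_1$.

\bigskip

\noindent{\bf Step 4}. Fundamental classes and the intersection number.

\bigskip

We use genuine equivariant stable homotopy theory \cite{lms}. For a finite group $\Gamma$, a $\Gamma$-space $Z$ and a virtual representation $U$, write
\[
\pi_U(Z)=\{S^U,Z_+\}^\Gamma,\qquad \pi^U(Z)=\{Z_+,S^U\}^\Gamma .
\]
For $\Gamma=\Z_2$, let $\sigma$ be the sign representation and $\Phi$ the geometric fixed point functor. Recall that $\Phi$ preserves smash products and duals of finite spectra, takes the suspension spectrum of a space to that of its fixed set, and takes the transfer of a finite covering to the transfer of the covering of fixed sets. A map of $\Z_2$-spectra is an equivalence if its underlying map and its image under $\Phi$ are equivalences. The \emph{fixed degree} of a map of spheres is the degree of its image under $\Phi$.

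Suppose that $Z$ is homotopy equivalent to a closed manifold, ignoring the action. We call $c\in\pi_U(Z)$ a \emph{stable fundamental class} if its underlying Hurewicz image is an integral fundamental class.

\begin{proposition}\label{classes}
There are stable fundamental classes
\[
c_s\in\pi_{p_0+p_1\sigma}(\hat X,s),\qquad c_t\in\pi_{p_1+p_0\sigma}(\hat X,t)
\]
with the following property. Let $[\hat X^s]$ be the Hurewicz image of $\Phi c_s$, and let $[F]$ be the component in $F$ of the Hurewicz image of $\Phi c_t$. Then the intersection number in the Poincar\'e complex $\hat X$ is
\[
[\hat X^s]\cdot[F]=\pm2 .
\]
\end{proposition}

\begin{proof}
We construct $c_s$. The construction of $c_t$ is the same, with $p_0,p_1$ interchanged and $\Sigma_1,\Sigma_3$ in place of $\Sigma_0,\Sigma_2$.

Let $J$ be the unreduced suspension of $\bar Y$, a homotopy $(q-1)$-sphere. For $i=0,2$, let $J_i$ denote $J$ with the involution $g^is$. Its fixed set is a $p_0$-sphere. Put $U=p_0+(p_1-1)\sigma$. An identification of fixed spheres extends to a based equivariant map $S^U\to J_i$, since the remaining cells of $S^U$ are free and of dimension at most $q-1$. By the localization theorem of Smith theory, its degree is odd. In particular the two involutions have the same effect on orientations, so altering the map on a free top cell changes the degree by any even number. We thus obtain equivariant homotopy equivalences $S^U\to J_0$ and $S^U\to J_2$. After composing one of them with a reflection in a trivial coordinate, they are homotopic as maps to $J$.

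The map $Y_{(2)}\to\R/2\Z$ is equivariantly equivalent to the bundle projection $(\bar Y\times\R)/\langle g^2\rangle\to\R/2\Z$. The base is the circle $S^\sigma$, with two fixed vertices and one free edge. So $K_2/Y_{(2)}$ is the homotopy pushout of $J_0\leftarrow(\Z_2)_+\wedge J\to J_2$, and therefore
\[
K_2/Y_{(2)}\simeq S^\sigma_+\wedge S^U .
\]
Stably $S^\sigma_+\simeq S^\sigma\vee S^0$, where the first summand restricts on fixed sets to the difference of the two fixed points. We get a stable map $S^{p_0+p_1\sigma}\to K_2/Y_{(2)}$ that has underlying degree $\pm1$ and has degree $\pm1$ on each of the two fixed cones.

Next, the map $(X_2)_+\to K_2/Y_{(2)}$ that collapses everything outside the base chamber has an equivariant stable section. To see this, let $P_i$ be the result of doubling $K_2$ successively along the preimages of $Y_0,\dots,Y_{i-1}$, and let $B_i\subset P_i$ be the preimage of $Y_i\cup\dots\cup Y_{q-1}$. The collapse is the composite of the maps $P_{i+1}/B_{i+1}\to P_i/B_i$. Each of these collapses the second half of a double. That half is an equivariant retract, by folding, so each map is stably split.

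Lift our class to $X_2$ by this section, and transfer it to $\hat X$. The result $c_s$ has local degree $\pm1$ over the base chamber. Since $\hat X$ is connected, it is a stable fundamental class. The cycle $[\hat X^s]$ is an integral combination of cones, and those over the base chamber have coefficient $\pm1$. The same holds for $[F]$.

We compute the intersection number in the corresponding cover of $V$. Choose the equivalence $K\to C$ to be the identity on a collar of $Y$ and to preserve the complement of the collar. The images of our two cycles then meet only over the interiors of chambers. By Lemma \ref{isolate}, they meet only over the base chamber.

The preimage of the base chamber is $\bar C/\langle g^k\rangle$, where $\bar C$ is the universal cover of $C$. There, $\hat X^s$ gives chains bounded by $\Sigma_0$ and $\Sigma_k$, and $F$ gives a chain bounded by $\Sigma_1$. In the contractible manifold $\bar C$, the intersection number of two such chains is, up to sign, the linking number of their boundaries in $\bar Y$. Hence
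\[
[\hat X^s]\cdot[F]=\sum_{i\in\Z}\pm\lk(\Sigma_{ik},\Sigma_1).
\]
Since $k$ is even and greater than $2$, Proposition \ref{link} shows that only $i=0$ contributes, and the sum is $\pm2$.
\end{proof}

\bigskip

\noindent{\bf Step 5}. The obstruction to fibering.

\bigskip

Let $e=0$ or $1$, and let $Z=\hat X\times T^e$, with trivial action on the torus. Multiply $c_s$ and $c_t$ by a stable fundamental class of $T^e$, keeping the same names. Put $N=q+e$. Give $P=Z\times Z$ the involution
\[
\tau(x,y)=(sy,sx).
\]
Its fixed set $\{(x,sx)\}$ is a copy of $Z$. There are equivariant maps
\[
\delta\colon(Z,s)\to P,\quad \delta(x)=(x,x),\qquad
\gamma\colon(Z,t)\to P,\quad \gamma(x)=(x,g^{-1}x).
\]
On fixed sets they are the inclusions of $Z^s$ and $Z^t$ in $Z$.

The map $(x,y)\mapsto(x,sy)$ turns $\tau$ into the interchange of factors, and $\delta,\gamma$ into the graphs of $s,t$. So the smash square of the underlying class of $c_s$ is a stable fundamental class $c_P\in\pi_{N+N\sigma}(P)$, and $\Phi c_P$ is a stable fundamental class of $Z$. Cap product with $c_P$ is a map
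\[
\Map(P_+,S^{N+N\sigma})\to P_+
\]
of finite $\Z_2$-spectra. It is an equivalence, by ordinary Poincar\'e duality for $P$ and for $Z$. Therefore there is a class
\[
u\in\pi^{p_1+(p_0+e)\sigma}(P)\qquad\text{with}\qquad u\cap c_P=\delta_*c_s .
\]
The Hurewicz image of $\Phi u$ is Poincar\'e dual in $Z$ to $[\hat X^s]\times[T^e]$.

Identify $\R/k\Z$, with the involution $t$ and the base point $(k+1)/2$, with $S^\sigma$. The projection $Z\to T^e\times\R/k\Z$, followed by the collapse onto $S^e\wedge S^\sigma$, defines $\psi\in\pi^{e+\sigma}(Z,t)$. Our obstruction is
\[
\alpha=\langle\gamma^*u\cup\psi,\ c_t\rangle\ \in\ \{S^0,S^{(e+1)\sigma}\}^{\Z_2}.
\]
The class $\Phi\psi$ is the top class of $T^e$ on $F\times T^e$, and is zero on the rest of $Z^t$. By Proposition \ref{classes},
\begin{equation}\label{degree}
\deg\Phi\alpha=\pm[\hat X^s]\cdot[F]=\pm2 .
\end{equation}

\begin{proposition}\label{vanish}
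Let $\Gamma$ be a nontrivial cyclic $2$-group, acting linearly and freely on a sphere $B$ of positive dimension. Let $\Gamma$ act on $X$ and on $\sigma$ through $\Z_2$, and trivially on $T^e$. Suppose that
\[
(X\times T^e)\times_\Gamma B\to B/\Gamma
\]
is fiber homotopy equivalent to a bundle of closed manifolds. Then the composite $B_+\to S^0\xrightarrow{\alpha}S^{(e+1)\sigma}$ is stably $\Gamma$-null homotopic.
\end{proposition}

\begin{proof}
We regard all the classes above as $\Gamma$-equivariant. Let $s$ act on $B$ as a generator of $\Gamma$, let $g$ act trivially on $B$, and put $t=gs$. Then $Z\times B$ is a regular covering of $(X\times T^e)\times_\Gamma B$, with deck group generated by $g$ and $s$.

Let $E$ be the corresponding covering of the given manifold bundle. It is a bundle of closed manifolds over $B$ on which the deck group acts freely, and there is an equivariant fiber homotopy equivalence $E\to Z\times B$. The fiber product
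\[
Q=E\times_BE
\]
is a closed manifold. The formula for $\tau$ defines a free action of $\Gamma$ on $Q$, and $Q\to P\times B$ is a $\Gamma$-homotopy equivalence. The formulas for $\delta$ and $\gamma$ define equivariant embeddings of $(E,s)$ and $(E,t)$ in $Q$, compatible with these equivalences. Since $g$ has no fixed points, $\delta(E)$ is disjoint from $G=\gamma(E)$.

The linear sphere $B$ has a stable fundamental class $c_B$, by the Pontryagin--Thom construction. So $c=c_P\times c_B$ is a stable fundamental class of $Q$, say in degree $U$. Pulling $u$ back to $Q$, we have
\[
u\cap c=\delta_*(c_s\times c_B).
\]
This class comes from $Q-G$.

We claim that $u$ therefore vanishes on $G$. Since $Q/\Gamma$ and $G/\Gamma$ are compact ANRs, there is an equivariant map $\rho\colon Q\to Q$, equivariantly homotopic to the identity rel $G$, that retracts a neighborhood of $G$ onto $G$. The map $x\mapsto\rho(x)\wedge x$ from $Q_+$ to $Q/G\wedge(Q-G)_+$ defines a relative cap product
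\[
\cap\, c\colon\Map(Q/G,S^U)\to(Q-G)_+ ,
\]
compatible with the absolute one. On underlying homology it is the duality isomorphism $H^*(Q,G)\cong H_{\dim Q-*}(Q-G)$, so it is an underlying equivalence. Both sides are free $\Gamma$-spectra, because the dual of a finitely dominated free spectrum is free. So it is a $\Gamma$-equivalence. The same argument applies to the absolute cap product. It follows that $u$ comes from $Q/G$, which proves the claim.

Thus the pullback of $\gamma^*u$ to $(Z\times B,t)$ is zero. Multiplying by $\psi$ and taking the slant product with $c_t$, we find that the pullback of $\alpha$ to $B$ is zero.
\end{proof}

\bigskip

\noindent{\bf Step 6}. Nonexistence of loops and bundles.

\bigskip

\begin{lemma}\label{ktheory}
The composite in Proposition \ref{vanish} is not null in either of the following cases.
\begin{enumerate}
\item $\Gamma=\Z_2$ and $B=S^{e+2}$.
\item $e=1$, and $\Gamma\subset S^1$ acts by scalars on $B=S^{2m+1}\subset\mathbb C^{m+1}$, with $m\ge|\Gamma|$.
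\end{enumerate}
\end{lemma}

\begin{proof}
We use complex equivariant $K$-theory \cite{segal}. The group $\tilde K_{\Z_2}(S^{2\sigma})$ is free over the representation ring $R(\Z_2)$ on the Thom class $\lambda$. The restriction of $\lambda$ to $S^0$ has character $2$ at the generator $-1$ of $\Z_2$. By localization, the value at $-1$ of a pulled back class is computed on fixed sets.

(1) Suppose the composite is null. The cofiber of $B_+\to S^0$ is $S^{(e+3)\sigma}$, so $\alpha$ extends over this sphere. Desuspending, we get a stable equivariant map $\beta\colon S^{2\sigma}\to S^0$, whose fixed degree is $\pm2$ by \eqref{degree}. Write $\beta^*1=\chi\lambda$ with $\chi\in R(\Z_2)$. The fixed degree equals $2\chi(-1)$, so $\chi(-1)=\pm1$. The underlying map $S^2\to S^0$ has finite order, so $\chi(1)=0$. This contradicts $\chi(1)\equiv\chi(-1)\bmod 2$.

(2) Put $\chi=\alpha^*\lambda\in R(\Z_2)$. By \eqref{degree}, $\chi(-1)=\pm4$. If the composite is null, then $\chi$ lies in the kernel of $R(\Gamma)\to K_\Gamma(B)$. This kernel is generated by $(1-\xi)^{m+1}$, where $\xi$ is the standard character. Evaluating at a generator $\zeta$ of $\Gamma$ shows that $(1-\zeta)^{m+1}$ divides $4$ in $\Z[\zeta]$. But $1-\zeta$ is prime, and $4$ is a unit times $(1-\zeta)^{|\Gamma|}$. So $m+1\le|\Gamma|$, a contradiction.
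\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $M$ and $z$ be as in Step 2. Suppose there is a bundle over $\CP^m$ with fiber $M'\simeq M$ whose boundary map takes a generator to $z^l$, with $l\ne0$.

Since $B\hAut_0(M)$ is a $K(\Z,2)$, the boundary map determines the fiber homotopy type. So the bundle is fiber homotopy equivalent to
\[
(X\times_{\Z_2}S^1)\times_{S^1}S^{2m+1}\to\CP^m ,
\]
where the circle acts on $X\times_{\Z_2}S^1$ through the $\pm l$-th power of the action in Step 2.

Let $\Gamma$ be the Sylow $2$-subgroup of the group of $2l$-th roots of unity. A generator of $\Gamma$ has $l$-th power $-1$, so it acts by
\[
[x,y]\mapsto[x,-y]=[\iota x,y].
\]
Therefore the pullback of the fibration to $S^{2m+1}/\Gamma$ is doubly covered by $(X\times S^1)\times_\Gamma S^{2m+1}$, where $\Gamma$ acts through $\iota$ on $X$ and trivially on $S^1$. Pullbacks and finite covers of closed manifold bundles are closed manifold bundles. So the hypothesis of Proposition \ref{vanish} holds, with $e=1$ and $B=S^{2m+1}$.

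A loop of homeomorphisms with trace $z^l$ gives such a bundle over $\CP^1$, by clutching. If $l$ is odd, then $\Gamma=\Z_2$ and $B=S^3$, contradicting Lemma \ref{ktheory}(1). This proves the first statement.

For any $l\ne0$ we have $|\Gamma|\le2|l|$, so a bundle over $\CP^{2|l|}$ contradicts Lemma \ref{ktheory}(2). In particular every $M'$-bundle over $BS^1=\CP^\infty$ has trivial boundary map, and is fiber homotopically trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nielsen}]
Let $V$ and $h$ be as in Step 2. Suppose that a homeomorphism homotopic to $h$ has square isotopic to the identity. Then its mapping torus extends to a bundle over $\RP^2$ with fiber $V$. Since $\pi_1V$ is centerless, $B\hAut(V)$ is a $K(\Out(\pi_1V),1)$. So this bundle is fiber homotopy equivalent to $X\times_{\Z_2}S^2\to\RP^2$. Proposition \ref{vanish} with $e=0$ now contradicts Lemma \ref{ktheory}(1).
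\end{proof}

\begin{remark*}
In high dimensions, the restriction to odd powers in Theorem \ref{main}(1) is necessary. Running the suspension flow of $M$ twice around gives a path from the identity to a homeomorphism $f$, along which a point on the boundary of a chamber travels around $z$. On the mapping torus of each chamber, $f$ is the identity on the boundary. These pieces are aspherical, with the fundamental group of the Klein bottle. By \cite{fh}, $f$ is pseudoisotopic to the identity rel boundary on each of them. By \cite{hatcher,wald}, the group of isotopy classes of pseudoisotopies of such a piece has exponent two. So $f^2$ is isotopic to the identity rel the boundaries, and $z^2$ is the trace of a loop.
\end{remark*}

\begin{remark*}
The case $n=6$ is lost in Step 1. There $\kappa\cup t\kappa$ would be a classical link, and linking number zero does not make such a link trivial. Also, the double cover of $M$ is homotopy equivalent to $V\times S^1$, so Theorem \ref{main} does not persist in all finite covers of these examples.
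\end{remark*}

\end{document}
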